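\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The optimal exponent for nodal sets]{Nodal sets of Laplace eigenfunctions: the optimal exponent is $n^{2/3+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha_n$ be the infimum of the exponents $\alpha$ such that, on every compact $C^\infty$-smooth Riemannian manifold $\mathbb M$ of dimension $n$ without boundary, the Laplace eigenfunctions satisfy $H^{n-1}(\{\varphi_\lambda=0\})\le C(\mathbb M)\lambda^{\alpha}$. We prove that
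$$\alpha_n=n^{2/3+o(1)}\qquad\text{as } n\to\infty .$$
The upper estimate comes from an entropy bound for the set on which the doubling index of a harmonic function decays slowly. The examples for the lower estimate are built from thin coverings of Euclidean space by balls.
\end{abstract}
\maketitle

\section{Preliminaries}

Let $\mathbb M$ be a compact smooth Riemannian manifold of dimension $n$ without boundary, and let $\Delta\varphi_\lambda+\lambda\varphi_\lambda=0$, where $\lambda>0$ and $\varphi_\lambda\not\equiv0$. Yau's conjecture predicted that the Hausdorff measure $H^{n-1}(\{\varphi_\lambda=0\})$ is comparable to $\lambda^{1/2}$. Donnelly and Fefferman \cite{DF} confirmed it for real-analytic metrics. For smooth metrics Hardt and Simon \cite{HS} found an upper bound of exponential type. Logunov proved the conjectured lower bound \cite{L2} and the estimate \cite{L1}
\begin{equation}\label{poly}
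H^{n-1}(\{\varphi_\lambda=0\})\le C(\mathbb M)\,\lambda^{\alpha}
\end{equation}
with an unspecified $\alpha$ that depends only on $n$. For classes of metrics between analytic and smooth see \cite{He,Li}.

Denote by $\alpha_n$ the infimum of the exponents for which \eqref{poly} holds on all such manifolds of dimension $n$. Three recent preprints of OpenAI show that Yau's upper bound is true for $n=2$ \cite{O1}, that it is false for $n=3,4$ \cite{O2}, and that $\alpha_n\ge 1/2+\epsilon_0$ for $n\ge5$ with a fixed $\epsilon_0>0$ \cite{O3}. So an estimate of the form \eqref{poly} is what remains of the upper bound in the smooth category, and the problem is to find its exponent. We determine how the exponent grows with the dimension.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that for every $\eps>0$ and all $n\ge n_0(\eps)$,
$$c\,\frac{n^{2/3}}{(\log n)^{4/3}}\le\alpha_n\le n^{2/3+\eps}.$$
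\end{theorem}

The result is asymptotic. We do not compute $\alpha_n$ for any fixed $n\ge3$, and we obtain nothing new in low dimensions.

The upper estimate is deduced from a local statement about harmonic functions (Theorem \ref{volume}), for which we use the setting of \cite{L1}. Let $u\not\equiv0$ be harmonic on a connected smooth Riemannian manifold $(M,g)$ of dimension $n$. We work in normal coordinates near a point $O$; balls and cubes are Euclidean. The doubling indices of a ball and of a cube are
$$N(x,r)=\log_2\frac{\sup_{B(x,2r)}|u|}{\sup_{B(x,r)}|u|},\qquad N(Q)=\sup_{x\in Q,\ r<\diam Q}N(x,r).$$
We quote three results. They hold for balls and cubes in a small neighborhood of $O$, and neither the neighborhood nor the constants depend on $u$:
\begin{gather}
N(x,r')\ge N(x,r)/3-C\quad\text{if } r'>2r,\label{mono}\\
H^{n-1}(\{u=0\}\cap Q)\le C(\diam Q)^{n-1}N(Q)^{C(n)},\label{finite}\\
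H^{n-1}(\{u=0\}\cap B(x,r))\ge c\,r^{n-1}\quad\text{if }u(x)=0.\label{nad}
\end{gather}
The first follows from \cite[Lemma 1.3]{L1}, the second is \cite[Theorem 6.1]{L1}, and the third is the scaled form of \cite[Theorem 1.2]{L2}.

When the doubling index $N$ is large, $N^{-1}\log|u|$ is governed by a degenerate elliptic inequality. We understand it in the viscosity sense.

\medskip
\textbf{Definition.} A $C^2$ function $\psi$ is a \emph{barrier} at $x$ if $\nabla\psi(x)\ne0$ and $D^2\psi(x)$ has non-positive trace on every two-dimensional plane containing $\nabla\psi(x)$. The barrier is \emph{strict} if all these traces are negative. An upper semicontinuous function $\phi:\Omega\to[-\infty,\infty)$ is a \emph{subsolution} if $\phi-\psi$ never has a finite local maximum at a point where $\psi$ is a strict barrier.
\medskip

\begin{lemma}\label{limit}
Let metrics $g_k$ converge smoothly to the Euclidean metric in an open set $\Omega\subset\R^n$. Let $u_k$ be $g_k$-harmonic, $|u_k|\le1$, and $N_k\to\infty$. Then there is a subsolution $\phi$ such that, along a subsequence, for all compact $F\subset\Omega$ and open $U\subset\Omega$,
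\begin{equation}\label{hypo}
\limsup\frac{\log\max_F|u_k|}{N_k}\le\max_F\phi,\qquad
\liminf\frac{\log\sup_U|u_k|}{N_k}\ge\sup_U\phi .
\end{equation}
\end{lemma}

This is a consequence of H\"ormander's Carleman estimate; the proof is in Section \ref{aux}. Limits of this kind are used in \cite{O1} for $n=2$, where they are subharmonic.

Subsolutions obey a \emph{comparison principle}: if $U\Subset\Omega$, $\psi\in C(\overline U)$ is a barrier in $U$, and $\phi\le\psi$ on $\partial U$, then $\phi\le\psi$ in $U$. Indeed, $\psi-\delta e^{-\psi}$ is a strict barrier for every $\delta>0$. Put
$$\cM(y,\rho)=\max_{\overline B(y,\rho)}\phi .$$
The functions $a\log|x-y|+b$ with $a>0$ are barriers for $x\neq y$. Hence $\cM(y,\cdot)$, if finite, is a convex non-decreasing function of $\log\rho$. Its right derivative with respect to $\log\rho$ will be denoted by $D(y,\rho)$. It plays the role of the doubling index.

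Here is an informal explanation of the power $2/3$. Suppose that on a set $E$ the index $D$ loses only a fraction $\gamma$ of its value when $\rho$ is halved. Section \ref{seccusp} shows that, up to an error $\gamma\rho$, the set $E$ has two independent exterior normals at each point, and that they remain valid at the much larger scale $\rho/\sqrt\gamma$. The relative error is $\gamma^{3/2}$. Section \ref{secent} shows that for a set of codimension at most one this error cannot be much smaller than $1/n$, which is the relative thickness of the layer that carries the volume of a ball. Section \ref{secwells} shows that an error close to $1/n$ does occur.

The passage from counting cubes to nodal volume is taken from \cite{L1}. The passage from an envelope to eigenfunctions of a single smooth metric (Section \ref{seceig}) follows the scheme of \cite{O3}: wave packets under an envelope with a Hessian condition, a random sum with non-vanishing first jet, an exact correction of two coefficients, a simple eigenvalue, and a warped circle. We give a full proof because our envelopes are not smooth. The main new ingredients are in Sections \ref{seccusp}, \ref{secent} and \ref{secwells}.

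\section{Cusp lemma}\label{seccusp}

We call a pair of vectors $p_1,p_2$ a \emph{frame} if $|p_i|\le1$ and $|a_1p_1+a_2p_2|\ge|a|/16$ for all $a\in\R^2$. In this section $n$ is large, $L=n^{10}$, and the constants are absolute.

\begin{lemma}\label{cusp}
Let $n^{-1}\le\beta\le n^{-1/2}$, $\eta=6\beta\log L$ and $\rho>0$. Let $\phi$ be a subsolution in $\Omega\subset\R^n$. Let $E$ be a set of points $y$ such that $B(y,2L\rho)\subset\Omega$, the function $\cM(y,\cdot)$ is finite, and
\begin{equation}\label{slow}
0<D(y,L\rho)\le(1+\beta)D(y,\rho/L).
\end{equation}
Then to each $y\in E$ one can assign a frame $p_1(y),p_2(y)$ so that
$$p_i(y)\cdot(y'-y)\le C_1\big(\eta\rho+\eta^{1/4}\rho^{-1/2}|y'-y|^{3/2}\big)\qquad\text{for all }y'\in E.$$
\end{lemma}

\begin{proof}
We may assume that $\rho=1$, $y=0$, $\cM(0,1)=0$ and $D(0,1)=1$. Then $\cM(0,r)\le\log r+\beta\log L$ for $1/L\le r\le L$. If $y'\in E$ and $|y'|\le n$, then
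\begin{align*}
D(y',L)\log2&\ge\cM(y',L/2)-\cM(y',L/4)\\
&\ge\cM(0,L/2-n)-\cM(0,L/4+n)\ge(1-\beta)\log2 .
\end{align*}
So $D(y',r)\ge1-2\beta$ for $r\ge1/L$. We integrate this inequality downwards from $r=L/2$, where $\cM(y',L/2)\le\cM(0,L/2+n)$, and get
\begin{equation}\label{obst}
\phi(x)\le\log\max(|x-y'|,1/L)+\eta\qquad(|x|\le n^2,\ y'\in E,\ |y'|\le n).
\end{equation}
Call $\omega$ a \emph{contact point} if $1/2\le|\omega|\le2$ and $\phi(\omega)\ge\log|\omega|-6\eta$.

\emph{There are two independent contact points.} Since $\cM(0,r)<0$ for $r<1$, the function $\phi$ vanishes at some point of the unit sphere, say at $e_1$. Write $x=(x_1,x')$. On the cylinder $|x_1-1|\le1/2$, $|x'|\le1/4$ consider
$$\psi=\log|x|+\eta v,\qquad v=-2+32(x_1-1)^2-64|x'|^2 .$$
On a plane $P$ containing $\nabla\psi$ the trace of $D^2\log|x|$ equals $2|x|^{-4}\dist(x,P)^2=O(\eta^2)$, and the trace of $D^2v$ is at most $-64$. So $\psi$ is a barrier. On the two bases of the cylinder $v\ge2$, and $\phi\le\psi$ there by \eqref{obst} with $y'=0$. But $\phi(e_1)>\psi(e_1)$. Therefore $\phi>\psi$ at some point $\omega$ of the lateral surface, and this is a contact point because $v\ge-6$. The vectors $e_1$ and $\omega$ span a parallelogram of area $1/4$, and $1+|\omega|^2<4$. Hence $e_1/2,\omega/2$ is a frame.

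\emph{Every contact point $\omega$ satisfies $\omega\cdot y'\le C(\eta+\eta^{1/4}\ell^{3/2})$ for $y'\in E$, where $\ell=|y'|$.} This is trivial for $\ell\ge n$, so let $\ell<n$. By \eqref{obst}, $|\omega-y'|\ge e^{-7\eta}|\omega|$, which gives $2\omega\cdot y'\le\ell^2+56\eta$. This settles the case $\ell^2\le56\eta$. In the remaining case choose new axes in which $y'=\ell e_1$. Then $\omega$ lies in
$$U=\{x_1<\ell,\ n^{-2}<|x|<n^2\}.$$
Put
$$T(x)=|x|^2-\ell^2w(x_1/\ell),\qquad w(s)=(s_+^4+s_+^5)/100 .$$
We claim that $\frac12\log T$ is a barrier in $U$. By scaling it is enough to consider $\ell=1$ and $s=x_1\in[0,1]$. We have
$$0<|\nabla T|^2=4T-b,\qquad b=4(sw'-w)-w'^2\ge0 .$$
For $\nu=\nabla T/|\nabla T|$ and a unit vector $\xi\perp\nu$, the trace in question is a positive multiple of
$$T_{\nu\nu}+T_{\xi\xi}-\frac{|\nabla T|^2}{T}\le\frac bT-\frac{w''(2s-w')^2}{|\nabla T|^2}\le\frac{4b-w''(2s-w')^2}{4T}.$$
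The numerator is non-positive, since $w'\le0.09s^3$ and so
$$w''(2s-w')^2\ge\frac{4s^4}{100}(12+20s)(1-0.09s^2)\ge\frac{4s^4}{100}(12+16s)=16(sw'-w).$$
This proves the claim.

On the flat part of $\partial U$ we have $T=|x|^2-\ell^2/50\ge\max(|x-y'|^2,L^{-2})$. On the two spheres $T\ge(1-\eta)|x|^2$, because $\ell^2w\le\min(\ell^2,|x|^4/\ell^2)$ and $n^{-1/2}\le\ell\le n$. By \eqref{obst}, $\phi\le\frac12\log T+2\eta$ on $\partial U$, and hence in $U$. At the point $\omega$ this gives $\ell^2w(\omega_1/\ell)\le64\eta$. Thus $\omega\cdot y'=\ell\omega_1\le C\eta^{1/4}\ell^{3/2}$.
\end{proof}

\section{Entropy lemma}\label{secent}

Ordinary covering arguments lose a factor $C^n$ at each scale, which we cannot afford. We measure the size of a set by entropy instead.

Let $Y$ be a random vector in $\R^n$ with finitely many values. Put $Y_\sigma=Y+\mathbf B(\sigma^2)$, where $\mathbf B$ is an independent standard Brownian motion, and let $f_\sigma$ be the density of $Y_\sigma$. Define
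$$h(\sigma)=-\int f_\sigma\log f_\sigma,\qquad k(\sigma)=\sigma h'(\sigma)=\sigma^2\int\frac{|\nabla f_\sigma|^2}{f_\sigma}.$$
The last equality is de Bruijn's identity. One may think of $k(\sigma)$ as the codimension at scale $\sigma$. Fisher information decreases under convolution, so $k(\sigma)/\sigma^2$ is non-increasing and
\begin{equation}\label{kh}
k(\sigma)\le3\,(h(\sigma)-h(\sigma/2)).
\end{equation}

Let $\cF_\sigma$ be the $\sigma$-algebra generated by $Y_s$, $s\ge\sigma$, and let $\sigma'<\sigma$. Given $\cF_\sigma$, the law of $Y_{\sigma'}$ has density $f_{\sigma'}(\cdot)/f_\sigma(Y_\sigma)$ with respect to the Gaussian measure $\cG_{\sigma,\sigma'}$ with mean $Y_\sigma$ and covariance $(\sigma^2-\sigma'^2)I$. Its mean relative entropy is therefore $h(\sigma)-h(\sigma')$. By Jensen's inequality, for a function $F$ determined by $\cF_\sigma$,
$$\E F(Y_{\sigma'})\le h(\sigma)-h(\sigma')+\E\log\int e^F\,d\cG_{\sigma,\sigma'} .$$
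We need two consequences. If a set $S$ is determined by $\cF_\sigma$ and $\cG_{\sigma,\sigma'}(S)\le e^{-v}$, then $F=v\mathbf 1_S$ gives
\begin{equation}\label{set}
v\,\Prob(Y_{\sigma'}\in S)\le h(\sigma)-h(\sigma')+\log2 .
\end{equation}
A \emph{list} is a finite non-empty subset of the closed unit ball. If a list $\cL$ is determined by $\cF_\sigma$ and $\log|\cL|\le H$, then, taking for $F$ the best multiple of the maximum below, we get
\begin{equation}\label{max}
\E\max_{e\in\cL}e\cdot(Y_{\sigma'}-Y_\sigma)\le\sqrt{2(\sigma^2-\sigma'^2)(H+h(\sigma)-h(\sigma'))}.
\end{equation}

\begin{lemma}\label{entropy}
Let $0<\eps<1/10$ and $n\ge n_0(\eps)$. Put
$$r=n^{-1-\eps},\qquad\sigma_-=r/\log n,\qquad\sigma_+=n^{-1-\eps/2}.$$
Suppose that $\Prob(Y\in E)\ge0.99$, where $E$ is a finite set with frames $p_1(y),p_2(y)$ such that
\begin{equation}\label{hol}
p_i(y)\cdot(y'-y)\le r+|y'-y|^{3/2}\qquad(y,y'\in E).
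\end{equation}
Suppose also that $h(1)-h(n^{-3})\le100\log n$ and $k(\sigma_+)\le100$. Then
$$h(\sigma_+)-h(\sigma_-)>\tfrac32\log(\sigma_+/\sigma_-).$$
\end{lemma}

We will look at $E$ through smaller and smaller Gaussian windows and show that fewer and fewer directions $p_i$ are visible. Measuring the complexity of a set of gradients by its Gaussian width is an idea of Eldan \cite{E}. Step 3 below resembles Chatterjee's proof of the Sudakov--Fernique inequality \cite{Ch}, and Step 4 ends with the sample compression argument of Littlestone and Warmuth \cite{LW}.

\begin{proof}
Constants in this proof depend only on $\eps$, and $o(1)$ refers to $n\to\infty$. The letter $G$ denotes an independent standard Gaussian vector.

\emph{Step 1. Reduction to short lists.} Let $X=Y_{\sigma_-}$, and let $E'$ be the $r$-neighborhood of $E$. For $\chi=\min(1,\dist(\cdot,E)/r)$ we have $\E\chi(Y_{n^{-3}})\le0.01+o(1)$ and
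$$\Big|\frac d{d\sigma}\E\chi(Y_\sigma)\Big|=\sigma\Big|\int\nabla\chi\cdot\nabla f_\sigma\Big|\le\frac{\sqrt{k(\sigma)}}r .$$
By the Cauchy--Schwarz inequality, $\int_{n^{-3}}^{\sigma_-}\sqrt k\,d\sigma\le10\sigma_-\sqrt{\log n}=o(r)$. Hence $\Prob(X\in E')\ge0.99-o(1)$. Extend $p_i$ to $E'$ by its value at a nearest point of $E$. Then
\begin{equation}\label{hol2}
p_i(x)\cdot(x'-x)\le4r+2|x'-x|^{3/2}\qquad(x,x'\in E').
\end{equation}

Fix numbers, depending only on $\eps$, such that
$$\tfrac\eps4=a_0<\dots<a_{J-1}=\tfrac12+\tfrac\eps4<a_J=\tfrac12+\tfrac\eps2,\qquad a_{j+1}\le\tfrac32a_j .$$
Put $\ell_j=n^{-a_j}$, $\sigma_j=\ell_j/\sqrt n$, $w_j=n^{1+\eps/4}\sigma_j$ and $\delta=1/(1000J)$. Thus $w_0=\sqrt n$, $w_{J-1}=1$ and $\sigma_J=\sigma_+$. Let
$$H_j=w_j^2(\log n)^{2j+2}\quad(j<J),\qquad H_J=(\log n)^{4/5}.$$

\textbf{Claim.} {\it Let $p$ be $p_1$ or $p_2$. For each $j\le J$ there is a list $\cL_j$, determined by $\cF_{\sigma_j}$, such that $\log|\cL_j|\le H_j$ and}
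$$\Prob\big(X\in E',\ \dist(p(X),\cL_j)>(3j+1)\delta\big)\le2j\delta .$$

Let us first deduce the lemma. For $e_1,e_2$ from the final lists of $p_1,p_2$ consider
$$S(e_1,e_2)=\{x\in E':\ |x-Y_{\sigma_+}|\le2\ell_J,\ |p_i(x)-e_i|\le1/200\text{ for }i=1,2\}.$$
By \eqref{hol2}, any two points of this set satisfy $|e_i\cdot(x-x')|\le4r+|x-x'|/100$. Since $p_1(x),p_2(x)$ is a frame, it follows that $|x-x'|\le Cr$ whenever $x-x'$ lies in the plane spanned by $e_1,e_2$. By Fubini's theorem the $\cG_{\sigma_+,\sigma_-}$-measure of $S(e_1,e_2)$ is at most $C(r/\sigma_+)^2=Cn^{-\eps}$. The union of these sets has measure at most $n^{-\eps+o(1)}$, and it contains $X$ with probability at least $0.98$. Now \eqref{set} gives
$$h(\sigma_+)-h(\sigma_-)\ge(0.98\eps-o(1))\log n,$$
whereas $\frac32\log(\sigma_+/\sigma_-)=(0.75\eps+o(1))\log n$.

We prove the Claim by induction. For $\cL_0$ take a $\delta$-net of the unit ball with at most $(3/\delta)^n$ points. Suppose that $\cL_j$ is constructed, and write $\ell=\ell_j$, $\sigma=\sigma_j$, $\sigma'=\sigma_{j+1}$, $Z=Y_\sigma$, $Z'=Y_{\sigma'}$. Put
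$$b=1+\sqrt{k(\sigma')}+2\frac{\sigma'}\sigma\sqrt{H_j+100\log n},\qquad
v=\begin{cases}H_{j+1},&j+1<J,\\(\log n)^{3/2},&j+1=J.\end{cases}$$
In the first case $b\le Cw_{j+1}(\log n)^{j+1}$ by \eqref{kh}. In the second case $b\le C$, because $k(\sigma_+)\le100$. In both cases
\begin{equation}\label{param}
b+n\sigma'+\sqrt{\log n}=o(\sqrt v),\qquad b\sqrt v=o(H_{j+1}).
\end{equation}

\emph{Step 2. A convex function.} Let $W=\{x\in E':|x-Z|\le2\ell\}$ and $\Lambda=\delta/(4\ell)$. Note that $|X-Z|\le2\ell$ with probability $1-o(1)$. Let $\Pi$ be the nearest point projection onto the convex hull of $\cL_j$. For $x\in W$ put
$$\xi_x=p(x)+2\Lambda(x-Z),\qquad e_x=\Pi\xi_x,\qquad A_x(y)=\Lambda|x-Z|^2+\xi_x\cdot(y-x).$$
The standard properties of a projection onto a convex set give
\begin{gather}
|e_x-p(x)|\le\delta+\dist(p(x),\cL_j),\label{near}\\
|e_x-e_{x'}|^2\le(e_x-e_{x'})\cdot(\xi_x-\xi_{x'}).\label{firm}
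\end{gather}
By \eqref{hol2} and Young's inequality, for $x,x'\in W$,
$$A_{x'}(x)-A_x(x)=p(x')\cdot(x-x')-\Lambda|x-x'|^2\le4r+C\ell^3\le\sigma'\sqrt v .$$
The last step uses $r\le\sigma'$, $\ell^3\le\ell_{j+1}^2=n\sigma'^2$ and \eqref{param}. For $y,q\in\R^n$ define
$$\Psi(y,q)=\sup_{x\in W}\,(A_x(y)+q\cdot e_x),\qquad\Phi(y,q)=\Psi(y,q)-\Psi(y,0),$$
and let $\Phi=0$ if $W$ is empty. The function $\Phi$ is determined by $\cF_\sigma$. It is $4$-Lipschitz in $y$, convex in $q$, and $|\Phi|\le|q|$. Moreover,
\begin{equation}\label{lowPhi}
\Phi(x,q)\ge q\cdot e_x-\sigma'\sqrt v\qquad(x\in W).
\end{equation}

\emph{Step 3. Integration by parts.} We show that for every fixed $z\in\R^n$ and $\theta>0$,
\begin{equation}\label{flux}
\E\,\Phi(Z'+z,\theta G)\le\theta^2b/\sigma' .
\end{equation}
Condition on $\cF_\sigma$, and let $f$ be the conditional density of $Z'$. Replace $\Psi$ by $\widetilde\Psi=\tau^{-1}\log\sum_x\exp\tau(A_x(y)+q\cdot e_x)$, where $x$ runs over a finite subset of $W$. If $\pi_x$ are the terms of this sum normalized to have total mass one, then by \eqref{firm}
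$$\Delta_q\widetilde\Psi=\frac\tau2\sum\pi_x\pi_{x'}|e_x-e_{x'}|^2\le\frac\tau2\sum\pi_x\pi_{x'}(e_x-e_{x'})\cdot(\xi_x-\xi_{x'})=\dv_y\nabla_q\widetilde\Psi .$$
The vector $\nabla_q\widetilde\Psi$ lies in the convex hull of $\cL_j$. Hence, for every $q$,
$$\int\Delta_q\widetilde\Psi(y+z,q)f(y)\,dy\le\int\max_{e\in\cL_j}(-e\cdot\nabla\log f)\,f\,dy=:\mathcal I ,$$
and $\mathcal I\ge0$. The heat equation in $q$ shows that the conditional mean of $\widetilde\Psi(Z'+z,\theta G)-\widetilde\Psi(Z'+z,0)$ is at most $\theta^2\mathcal I/2$. Let $\tau\to\infty$ and then enlarge the finite set. By dominated convergence the same bound holds for $\Phi$. Finally,
$$-\nabla\log f(y)=-\nabla\log f_{\sigma'}(y)+\frac{y-Z}{\sigma^2-\sigma'^2},$$
so $\E\,\mathcal I\le b/\sigma'$ by the definition of $k$ and by \eqref{max}. This proves \eqref{flux}.

Take $\theta=\sigma'v^{1/4}b^{-1/2}$ and write $\cG=\cG_{\sigma',\sigma_-}$. By convexity $\E_G\Phi(y,\theta G)\ge0$. Averaging \eqref{flux} in $z$ and applying Markov's inequality, we see that
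\begin{equation}\label{goodwin}
\int\E_G\Phi(y,\theta G)\,d\cG(y)\le\sigma'\sqrt v/\delta
\end{equation}
outside an event in $\cF_{\sigma'}$ of probability at most $\delta$. On that event put $\cL_{j+1}=\{0\}$.

\emph{Step 4. The new list.} Condition on $\cF_{\sigma'}$ and assume \eqref{goodwin}. Take $m=\lceil e^v\rceil$ independent samples $x_i$ from $\cG$. Let $T=\{e_{x_i}:x_i\in W\}$, and let $w(T)=\E_G\max_{e\in T}G\cdot e$ be its Gaussian width (zero if $T$ is empty). For fixed $q$, Gaussian concentration for the $4$-Lipschitz function $\Phi(\cdot,q)$ gives
$$\E\max_i\Phi(x_i,q)\le\int\Phi(y,q)\,d\cG(y)+4\sigma'\sqrt{2\log m}.$$
Together with \eqref{lowPhi} and \eqref{goodwin} this yields $\theta\,\E w(T)\le C\sigma'\sqrt v$. So $w(T)^2\le Cb\sqrt v$ with probability at least $1/2$. Sudakov's inequality \cite{LT} says that a $\delta$-separated subset of $T$ has at most $\exp(Cw(T)^2/\delta^2)$ points. Thus, with probability at least $1/2$, the set $T$ contains a $\delta$-net of itself with at most $m_1=\exp(Cb\sqrt v)$ points. By \eqref{param}, $m_1\le e^{v/4}$.

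For a set $I$ of at most $m_1$ indices let $S_I$ be the set of $x\in W$ such that $|e_x-e_{x_i}|>\delta$ for all $i\in I$ with $x_i\in W$. We have shown that with probability at least $1/2$ some $S_I$ contains no sample. On the other hand, $S_I$ is independent of the samples with indices outside $I$. So the probability that some $S_I$ with $\cG(S_I)>e^{-v/2}$ contains no sample is at most
$$(m+1)^{m_1}\exp\big(-(m-m_1)e^{-v/2}\big)<1/2 .$$
Hence there is a list of at most $m_1$ points with rational coordinates such that
$$S=\{x\in W:\ e_x\text{ is at distance more than }2\delta\text{ from the list}\}$$
satisfies $\cG(S)\le e^{-v/2}$. Let $\cL_{j+1}$ be the first such list in a fixed enumeration, so that the choice is measurable. By \eqref{param}, $\log|\cL_{j+1}|\le H_{j+1}$. By \eqref{set} and \eqref{param}, the probability that \eqref{goodwin} holds and $X\in S$ is $o(1)$. In view of \eqref{near}, the distance from $p(X)$ to the list has grown by at most $3\delta$, except on an event of probability $\delta+o(1)$. The Claim follows.
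\end{proof}

\section{Counting cubes with large doubling index}

The next theorem is a quantitative form of \cite[Theorem 5.1]{L1}. Averaging entropy over scales, as we do in its proof, is a familiar device in fractal geometry; see \cite{HoS}.

\begin{theorem}\label{cubes}
Let $0<\eps<1/10$, $n\ge n_0(\eps)$ and $\gamma=n^{-2/3-\eps}$. There are an integer $A=A(n,\eps)\ge2$ and positive numbers $N_0,r_0$, depending on $M,g,O,\eps$, with the following property. Let a cube $Q\subset B(O,r_0)$ be divided into $A^n$ equal subcubes $q$, and let $N\ge\max(N(Q),N_0)$. Then $N(q)>A^{-\gamma}N$ for at most $\frac12A^{n-1}$ of them.
\end{theorem}

\begin{proof}
Suppose that the statement fails for some large $A$. Then there are counterexamples $u_k,Q_k,N_k$ with $N_k\to\infty$ and $Q_k$ shrinking to $O$. Rescale $Q_k$ to $Q=[-1/2,1/2]^n$, and normalize so that the supremum of $|u_k|$ over $\Omega=B(0,2\sqrt n)$ is $1$. Let $\phi$ be given by Lemma \ref{limit}.

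The bound on the doubling index gives $\sup_{B(y,2^{-j}\sqrt n)}|u_k|\ge2^{-(j+2)N_k}$ for $y\in Q$ and $j\ge0$. So $\cM(y,\cdot)$ is finite, and hence continuous. By \eqref{hypo},
$$N_k^{-1}\log\sup_{B(y_k,\rho)}|u_k|\to\cM(y,\rho)\qquad\text{if }y_k\to y\in Q,\ \rho\le2 .$$
In particular, $D(y,1)\le1$. Passing to a subsequence, we may assume that the same subcubes, more than $\frac12A^{n-1}$ of them, have $N(q)>A^{-\gamma}N_k$ for all $k$. By \eqref{mono} with $r'=3\sqrt n/A$, each of these closed subcubes contains a point $y$ with
\begin{equation}\label{Dvar}
A^{-\gamma}/3\le D(y,6\sqrt n/A)\le D(y,1)\le1 .
\end{equation}
Let $Y$ be the point that corresponds to a uniformly chosen subcube of this family. Then $f_{1/A}\le C(n)A$ and $h(1)\le C(n)$, so
\begin{equation}\label{hvar}
h(1)-h(1/A)\le\log A+C(n).
\end{equation}

Put $\beta=10^6\gamma\log n$, and take $L,\eta,C_1$ from Lemma \ref{cusp}. Choose a random scale $\rho\in[n^{20}/A,n^{-20}]$ with $\log\rho$ uniformly distributed, and put $R=\rho/(C_1^2\sqrt\eta)$. Note that $\rho\le R\le n\rho$. Below, $o(1)$ refers to $A\to\infty$ and is uniform for fixed $n$ and $\eps$. By monotonicity, Fubini's theorem, \eqref{Dvar} and \eqref{hvar},
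\begin{gather*}
\E\log\frac{D(Y,L\rho)}{D(Y,\rho/L)}\le(\gamma+o(1))\,20\log n,\qquad \E\,k(\sigma_+R)\le1+o(1),\\
\E\,[h(sR)-h(s'R)]\le(1+o(1))\log(s/s')\qquad(n^{-3}\le s'<s\le1).
\end{gather*}
Let $E_\rho$ be the set of values of $Y$ that satisfy \eqref{slow}. Consider four conditions on $\rho$:
\begin{gather*}
\Prob(Y\in E_\rho\mid\rho)\ge0.99,\qquad h(R)-h(n^{-3}R)\le100\log n,\\
k(\sigma_+R)\le100,\qquad h(\sigma_+R)-h(\sigma_-R)\le\tfrac32\log(\sigma_+/\sigma_-).
\end{gather*}
By Markov's inequality they fail with probabilities at most $0.004$, $0.03$, $0.01$ and $2/3$ respectively, up to $o(1)$. So for $A\ge A(n,\eps)$ some $\rho$ satisfies all four.

Apply Lemma \ref{cusp} to $E_\rho$ and divide all lengths by $R$. The coefficient of $|y'-y|^{3/2}$ becomes $1$, and the constant term becomes $C_1^3\eta^{3/2}\le n^{-1-\eps}$. This is \eqref{hol}. The four conditions now contradict Lemma \ref{entropy} for $Y/R$.
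\end{proof}

\section{The upper estimate of the exponent}

\begin{theorem}\label{volume}
Let $0<\eps<1/10$ and $n\ge n_0(\eps)$. There are $r_0,C>0$, depending on $M,g,O,\eps$, such that for every harmonic function $u\not\equiv0$ on $M$ and every cube $Q\subset B(O,r_0)$,
$$H^{n-1}(\{u=0\}\cap Q)\le C(\diam Q)^{n-1}(1+N(Q))^{2n^{2/3+\eps}}.$$
\end{theorem}

\begin{proof}
As in \cite{L1}, let $F(N)$ be the supremum of $H^{n-1}(\{u=0\}\cap Q)/(\diam Q)^{n-1}$ over all $u$ and $Q\subset B(O,r_0)$ with $N(Q)\le N$. It is finite by \eqref{finite}. For $N\ge N_0$ Theorem \ref{cubes} gives
$$F(N)\le\tfrac12F(N)+A\,F(A^{-\gamma}N).$$
So $F(N)\le A^2F(A^{-\gamma}N)$, and iteration yields $F(N)\le C(1+N)^{2/\gamma}$.
\end{proof}

\begin{proof}[Proof of the upper estimate in Theorem \ref{main}]
The function $u=\varphi_\lambda(x)e^{\sqrt\lambda t}$ is harmonic on $\mathbb M\times\R$, and its zero set is $\{\varphi_\lambda=0\}\times\R$. By the Donnelly--Fefferman estimate \cite{DF}, its doubling index on small balls is at most $C\sqrt\lambda$. Cover $\mathbb M\times[0,1]$ by finitely many small cubes and apply Theorem \ref{volume} in dimension $n+1$. This gives $\alpha_n\le(n+1)^{2/3+\eps}$, which suffices since $\eps$ is arbitrary.
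\end{proof}

\section{A function with many wells}\label{secwells}

We turn to the lower estimate. From now on $d$ is a large even integer and $\mathbb B$ is the closed unit ball of $\R^d$. Let $\mathcal A$ be the set of pairs $(p,A)$, where $p\ne0$ is a vector and $A$ is a symmetric matrix with positive trace on \emph{some} two-dimensional plane containing $p$. This set is open.

\medskip
\textbf{Definition.} A Lipschitz function $\phi$, defined near a closed set $F$, is \emph{admissible} on $F$ if there are $\varrho>0$ and a compact set $\mathcal K\subset\mathcal A$ such that for each $x\in F$, with some $(p,A)\in\mathcal K$,
$$\phi(x+y)\ge\phi(x)+p\cdot y+\tfrac12A(y,y)\qquad(|y|\le\varrho).$$
We refer to $\varrho$, $\mathcal K$ and the Lipschitz constant as the \emph{data} of $\phi$.
\medskip

By Taylor's formula it is enough to touch $\phi$ from below, on balls of a fixed radius, by functions that are bounded in $C^3$ and whose first two derivatives at the point of contact lie in a compact subset of $\mathcal A$. The maximum of two admissible functions is admissible.

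\begin{theorem}\label{wells}
There are numbers $0<\Gamma\le C(d^{-1}\log^2d)^{2/3}$, with $C$ absolute, and $0<\varsigma<1$, an admissible function $\Phi:\mathbb B\to(0,1)$, at least $\varsigma^{1/4-d}$ disjoint closed balls $B_i\subset B(0,1/d)$ of radius $\varsigma$, and numbers $l_i$ such that
$$\Phi<l_i\ \text{ on }\tfrac1{32}B_i,\qquad\Phi>l_i+\varsigma^{3\Gamma}\ \text{ on }\partial B_i .$$
\end{theorem}

Put
$$J=\lceil\log_2d\rceil,\quad m=\Big\lfloor\frac{d-1}J\Big\rfloor,\quad s=\frac{10\log m}m,\quad\kappa=s^{2/3},\quad\Gamma=C_0\kappa,$$
where $C_0>4096$ is an absolute constant to be chosen. We use three sequences of scales:
$$\rho_j=2^{-j},\qquad R_j=\kappa^{-1/2}\rho_j,\qquad\sigma_j=\kappa\rho_j=sR_j .$$
Since $2^{-J}\le s/10$, we have $R_{j+J}\le\sigma_j/10$.

By Rogers' theorem \cite{R} there is a periodic set $\Lambda\subset\R^m$ such that the closed unit balls centered at its points cover $\R^m$ with density at most $m\log m+m\log\log m+5m\le m^2$. The concentric balls of radius $1-s/2$ cover at most a fraction $m^2(1-s/2)^m<0.1$ of the space.

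Split the first $mJ$ coordinates of $\R^d$ into $J$ groups of size $m$. The last coordinate $x_d$ is not used. Fix a large integer $k$. For $0\le j<k+J$ choose vectors $v_j\in\R^m$, and define inductively
$$X_j=(R_j\Lambda+v_j)\cup\{t_{j-J}\ge\sigma_{j-J}\},\qquad t_j=R_j-\dist(\cdot,X_j),$$
where the second set is omitted for $j<J$. Then $0\le t_j\le R_j$ and $X_j\subset X_{j+J}$. We regard $t_j$ as a function on $\R^d$ that depends only on the group number $j\bmod J$.

Let $\mathcal E$ be the set where $t_j\le\sigma_j/2$ for all $j$. A point with $t_{j-J}\le\sigma_{j-J}/2$ is at distance at least $\sigma_{j-J}/2>R_j$ from $\{t_{j-J}\ge\sigma_{j-J}\}$. So a point belongs to $\mathcal E$ as soon as, for every $j$, its distance to $R_j\Lambda+v_j$ in the corresponding group is at least $(1-s/2)R_j$. For independent shifts $v_j$, uniform modulo the periods, this has probability at least $0.9^{k+J}$. We fix the shifts so that
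\begin{equation}\label{volE}
|\mathcal E\cap B(0,1/(2d))|\ge c(d)\,0.9^k .
\end{equation}

Let $g_j(t)=(R_j/4)^2\sin^2(4t/R_j)$ and $\sigma_*=\sigma_{k+J}/k$. Let $S_j$ be the continuous function that equals $g_j$ on $[\sigma_*,\pi R_j/8]$ and is constant on each of the two remaining half-lines. It is non-decreasing, $S_j\ge g_j$ on $[0,\infty)$, and $\sqrt{S_j}$ is $1$-Lipschitz and at most $R_j/4$. For $0\le\tau\le k$ define $q_\tau>0$ by
\begin{equation}\label{qdef}
q_\tau^2=\sum_{j<\tau}S_j(t_j-\sigma_j)+\sum_{j=\tau}^{\tau+J-1}S_j(t_j+\sigma_j).
\end{equation}
By the triangle inequality,
\begin{equation}\label{qclose}
|q_{\tau+1}-q_\tau|\le2\sigma_\tau+R_{\tau+J}\le3\kappa\rho_\tau .
\end{equation}

\begin{lemma}\label{power}
The function $q_\tau^\Gamma$ is admissible on $\{q_\tau\le4\rho_\tau\}$.
\end{lemma}

\begin{proof}
Fix a point $x$ of this set and one group of variables, which we denote by $z$. Among the terms of \eqref{qdef} that depend on $z$, let $j$ be the first whose argument at $x$ exceeds $\sigma_*$. The earlier terms attain their global minimum at $x$. If there are later terms, then $j<\tau$ and $t_j(x)>\sigma_j$. So $z(x)$ belongs to $X_{j+J},X_{j+2J},\dots$, and all later terms equal their maximum near $x$. If $\dist(z(x),X_j)\le R_j/4$, then the $j$-th term also equals its maximum near $x$.

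Otherwise let $z_j$ be a point of $X_j$ nearest to $z(x)$, and put $\lambda_j=\mathrm{const}-|z-z_j|$. Choose the constant so that $\lambda_j(x)$ is the smaller of $\pi R_j/8$ and the argument of the $j$-th term at $x$. Then $g_j(\lambda_j)$ touches the $j$-th term from below at $x$. Doing this for all groups, we find that $q_\tau^2$ is touched from below at $x$ by
$$T=c+\sum_{j\in I}g_j(\lambda_j),\qquad c\ge0,$$
where $I$ has at most one index from each group. The terms with indices $\tau$ and $\tau+1$ are below their maximum, since $4\rho_\tau<R_{\tau+1}/4$. Hence $\tau,\tau+1\in I$.

We compute at $x$. The vectors $\nabla\lambda_j$ are orthonormal, and each $D^2\lambda_j$ annihilates all of them. So on their span $\nabla T=(g_j')$ and $D^2T=\operatorname{diag}(g_j'')$. We have the identities
$$g_j''+2=\frac{g_j'^2}{g_j}=4-\frac{64g_j}{R_j^2}.$$
Let $g_*=\max(g_\tau,g_{\tau+1})$. Then $\sigma_\tau^2/4\le g_*\le T\le16\rho_\tau^2$, and $|\nabla T|^2\ge2g_*$. For $\nu=\nabla T/|\nabla T|$ the Cauchy--Schwarz inequality gives
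$$T_{\nu\nu}+2=\frac{\sum g_j'^4/g_j}{\sum g_j'^2}\ge\frac{\sum g_j'^2}{\sum g_j}\ge\frac{|\nabla T|^2}T .$$
Choose a unit vector $\xi\perp\nu$ in the span of $\nabla\lambda_\tau$ and $\nabla\lambda_{\tau+1}$. Then
$$T_{\xi\xi}\ge2-64g_*/R_{\tau+1}^2\ge2-4096\kappa g_*/T .$$
The trace of $D^2(T^{\Gamma/2})$ on the plane of $\nu$ and $\xi$ is $\frac\Gamma2T^{\Gamma/2-1}$ times
$$T_{\nu\nu}+T_{\xi\xi}-\Big(1-\frac\Gamma2\Big)\frac{|\nabla T|^2}T\ge(\Gamma-4096\kappa)\frac{g_*}T>0 .$$
The bounds are uniform in $x$, because $g_*\ge\sigma_\tau^2/4$, $|z(x)-z_j|\ge R_j/4$ and $\lambda_j(x)\ge\sigma_*$.
\end{proof}

\begin{lemma}\label{dig}
Let $\phi$ be admissible on $\mathbb B$ and independent of $x_d$. There are $b,c\in(0,1/2)$, depending only on the data, and an admissible function $\widetilde\phi$ such that $\widetilde\phi=\phi$ near $\partial\mathbb B$, $|\widetilde\phi-\phi|\le1$, and
$$\max_{|x|\le b/32}\widetilde\phi+c\le\min_{|x|=b}\widetilde\phi .$$
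\end{lemma}

\begin{proof}
Take a cut-off $0\le\chi\le1$, supported inside $\mathbb B$ and equal to $1$ on $B(0,1/2)$. Put
$$\widetilde\phi=\phi+\delta\chi\max_\pm|x\pm(b/32)e_d|^{1/2}.$$
At a given point let $(p,A)$ be the pair for $\phi$, and let $v=x\pm(b/32)e_d$ realize the maximum. For $|x|\ge1/2$ the pair changes by $O(\delta)$ and stays in $\mathcal A$. Let $|x|<1/2$. The new gradient is not zero, because $p_d=0$ and $v_d\ne0$. It differs from $p$ by $\frac\delta2|v|^{-1/2}$. The added Hessian has trace at least $\frac\delta4|v|^{-3/2}$ on every two-dimensional plane.

If $\delta|v|^{-1/2}\le c_1$, with $c_1$ small in terms of the data, then $A$ still has positive trace on a plane containing the new gradient. Otherwise the added trace exceeds $c_1^3/(4\delta^2)$, which dominates $A$ for small $\delta$. So $\widetilde\phi$ is admissible for a $\delta$ that does not depend on $b$; the uniformity follows by compactness. The required gap is at least $\frac34\delta\sqrt b-2b\operatorname{Lip}\phi$, and this is positive for small $b$.
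\end{proof}

\begin{proof}[Proof of Theorem \ref{wells}]
Put $\phi_\tau=2\rho_\tau^\Gamma q_\tau^\Gamma-\rho_\tau^{2\Gamma}$. Where $q_\tau=\zeta\rho_\tau$ with $1/2\le\zeta\le1$, inequality \eqref{qclose} gives
\begin{align*}
\rho_\tau^{-2\Gamma}(\phi_\tau-\phi_{\tau+1})&=(1-2^{-\Gamma})(2\zeta^\Gamma-1-2^{-\Gamma})+O(\Gamma\kappa)\\
&=\Gamma^2\big(\log2\cdot\log(2\zeta^2)+O(\Gamma+1/C_0)\big),
\end{align*}
with absolute implied constants. Fix $C_0$ so that, for large $d$, this is positive at $\zeta=0.9$ and negative at $\zeta=0.6$.

Start with $\Phi_0=\phi_0$ on $\{q_0<4\}$. This set contains $\mathbb B$, since $q_0$ is $1$-Lipschitz and $q_0\le4\kappa$ on $\mathcal E$. Define
$$\Phi_{\tau+1}=\begin{cases}\Phi_\tau,&q_\tau\ge0.9\rho_\tau,\\ \max(\phi_\tau,\phi_{\tau+1}),&0.6\rho_\tau\le q_\tau\le0.9\rho_\tau,\\ \phi_{\tau+1},&q_\tau\le0.6\rho_\tau.\end{cases}$$
By \eqref{qclose} and induction, $\Phi_\tau=\phi_\tau$ on $\{q_\tau\le\rho_\tau\}$, so the formulas agree near the two interfaces. On that set $q_{\tau+1}<4\rho_{\tau+1}$. Therefore $\Phi_k$ is admissible on $\mathbb B$ by Lemma \ref{power}, and $|\Phi_k|\le3$.

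Let $x\in\mathcal E\cap B(0,1/(2d))$. In $B(x,\sigma_k/2)$ all terms of $q_k^2$ with $j<k$ are constant, and $\sigma_k/2\le q_k\le4\sigma_k$. So $\Phi_k=\phi_k$ there. Only the $J$ terms with $j\ge k$ enter the proof of Lemma \ref{power} in this ball. For them $\lambda_j\ge\sigma_j$ at the point of contact, and their scales are comparable to $\rho_k$ with constants depending on $d$. Hence the function
$$y\mapsto\rho_k^{-2\Gamma}\Phi_k(x+\sigma_ky/4)$$
is admissible on $\mathbb B$ with data that depend on $d$, but not on $k$ or $x$.

By \eqref{volE} there are at least $c(d)\,0.9^k2^{kd}$ such points $x$ that are $\sigma_k$-separated. Apply Lemma \ref{dig} around each of them. Then bring the range of the function into $(0,1)$ by a fixed affine map. We get wells of radius $\varsigma=c'(d)2^{-k}$ and of depth at least $c''(d)2^{-2\Gamma k}$. Since $0.9>2^{-1/4}$, for large $k$ their number exceeds $\varsigma^{1/4-d}$ and their depth exceeds $\varsigma^{3\Gamma}$.
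\end{proof}

We now put a copy of $\Phi$ into each well and repeat. Let $\vartheta=\varsigma^{3\Gamma}$, and let $y_i$ be the center of $B_i$. Put $\psi_0=\Phi$, $\psi_{l+1}=\Phi$ outside the balls $B_i$, and
$$\psi_{l+1}(x)=\max\big(\Phi(x),\ l_i+\vartheta\psi_l((x-y_i)/\varsigma)\big)\qquad(x\in B_i).$$
The first entry is the larger one in a fixed neighborhood of $\partial B_i$, and the second is the larger one on $\frac1{32}B_i$. So $0<\psi_l<1$, the functions $\psi_l$ increase uniformly to a continuous limit $\psi_\infty$, and induction on $l$ gives the following properties.
\begin{itemize}
\item[(a)] $\psi_l$ is $C\varsigma^{-l}$-Lipschitz.
\item[(b)] There are $\varrho>0$ and a compact $\mathcal K\subset\mathcal A$, independent of $l$, such that for each $x\in\mathbb B$, with some $0\le j\le l$ and $(p,A)\in\mathcal K$,
$$\psi_l(x+\varsigma^jy)\ge\psi_l(x)+\vartheta^j\big(p\cdot y+\tfrac12A(y,y)\big)\qquad(|y|\le\varrho).$$
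\item[(c)] For $l\ge1$ there are at least $\varsigma^{l(1/4-d)}$ disjoint balls $B\subset B(0,1/d)$ of radius $\varsigma^l$ such that the oscillation of $\psi_l$ on $\frac1{32}B$ is at least $\vartheta^{l+1}$. We call them the balls of generation $l$.
\end{itemize}

\section{The lower estimate of the exponent}\label{seceig}

On the round sphere $S^d$ use stereographic coordinates $x$ in which the first $d$ ambient coordinates are $2\eps_0x_j/(1+\eps_0^2|x|^2)$. The number $\eps_0\in(0,1)$ will be small in terms of $\mathcal K$. A \emph{pair} consists of smooth functions $a,b$ on $S^d$ such that $a-1$ and $b-1$ are supported in $\mathbb B$ and have $C^1$ norms less than $1/2$ in these coordinates. We study the eigenvalue problem
\begin{equation}\label{weighted}
\dv(a\nabla u)+\lambda bu=0,
\end{equation}
where $\dv$ and $\nabla$ refer to the round metric.

Write $z_j=x_{2j-1}+ix_{2j}$ for $j\le d/2$, and put
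$$u_0=(1+\eps_0^2|x|^2)^{-N}\sum_j\operatorname{Re}z_j^N,\qquad\phi_*=\log\frac{\max_j|z_j|}{1+\eps_0^2|x|^2}.$$
The function $u_0$ is a spherical harmonic with eigenvalue $N(N+d-1)$. The Euclidean gradient of the sum has length $N(\sum|z_j|^{2N-2})^{1/2}$. Hence the first jet $\mathbf ju_0=(u_0,\partial u_0)$ satisfies
\begin{equation}\label{basejet}
|\mathbf ju_0|\ge\tfrac13e^{N\phi_*}\qquad\text{on }\mathbb B.
\end{equation}
For $t\in[-\log d,1-\log d]$ let $U(t)=\{x\in\mathbb B:\psi_\infty+t>\phi_*\}$. Since $d$ is large, $U(t)\subset B(0,1/2)$. Also $\psi_l+t>\phi_*$ on $B(0,1/d)$ for all $l$.

\begin{lemma}\label{step}
Let $-\log d\le t<t'\le1-\log d$, and let $(a,b)$ be a pair that equals $(1,1)$ outside a compact subset of $U(t)$. Let $\nu\ge2$ be an integer and $\delta>0$. For all large $l$ there is a pair, $\delta$-close to $(a,b)$ in $C^\nu$ and equal to $(1,1)$ outside a compact subset of $U(t')$, for which
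$$\lambda=N(N+d-1),\qquad N=\lceil\varsigma^{-4\Gamma l}\rceil,$$
is a simple eigenvalue of \eqref{weighted}, with an eigenfunction that changes sign in every ball of generation $l$.
\end{lemma}

\begin{proof}
Put $W=\exp\big(N\max(\psi_l+t,\phi_*)\big)$. Exponents denoted by $C$ depend only on $d$ and $\nu$, and $N$ is large in terms of all other data. By (a), $\log W$ is $N^C$-Lipschitz on $\mathbb B$. Let $P$ be a large number, to be chosen after all the exponents $C$.

\emph{Step 1. Wave packets.} Fix $t''\in(t,t')$. The set $F=\{x\in\mathbb B:\psi_\infty+t''\ge\phi_*\}$ is a compact subset of $U(t')$. For $x_0\in F$ take $j,p,A$ from (b), and put
$$x=x_0+\varsigma^jy,\qquad h=(N\vartheta^j)^{-1}\in[N^{-1},N^{-1/4}].$$
Equation \eqref{weighted} becomes $h^2(\Delta_y+\mathbf v\cdot\nabla_y)u+Vu=0$, where
$$V=\frac\lambda{N^2}\Big(\frac\varsigma\vartheta\Big)^{2j}\,\frac ba\,\frac{4\eps_0^2}{(1+\eps_0^2|x|^2)^2}.$$
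Since $\varsigma<\vartheta$, the coefficients are bounded in $C^\infty$ uniformly in $l$ and $x_0$, and $|V|+|\nabla V|=O(\eps_0^2)$ uniformly over all pairs. We fix $\eps_0$ so that Lemma \ref{beam} below applies.

Multiply the functions from that lemma by $e^{N(\psi_l(x_0)+t)}$. By (b) we get $d+1$ real functions $v$, supported in $B(x_0,N^{-1/12})$, such that
\begin{equation}\label{packets}
|\partial^\alpha v|\le N^Ce^{N(\psi_l+t)},\qquad|\partial^\alpha(\dv(a\nabla v)+\lambda bv)|\le N^{-P}W
\end{equation}
for $|\alpha|\le\nu+2$. The matrix of their first jets at $x_0$ has an inverse of norm at most $N^Ce^{-N(\psi_l+t)}$. By \eqref{packets} and (a), a bound of the same form holds within distance $N^{-C_2}$ of $x_0$, if $C_2=C_2(d,\nu)$ is large.

\emph{Step 2. A sum with non-vanishing jet.} Take these functions for all $x_0$ in an $N^{-C_2}$-net of $F$ with at most $N^C$ points. Let $u$ be $u_0$ plus their linear combination with independent coefficients, uniformly distributed in $[-1,1]$. For every choice of the coefficients,
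\begin{equation}\label{upjet}
|\partial^\alpha u|\le N^CW\qquad\text{on }\mathbb B,\quad|\alpha|\le\nu+2 .
\end{equation}
We claim that for some choice
\begin{equation}\label{lowjet}
|\mathbf ju|\ge N^{-C}W\qquad\text{on }\mathbb B.
\end{equation}
Let $F_1=\{x\in\mathbb B:e^{N\phi_*}\le N^{C_3}e^{N(\psi_l+t)}\}$. If $C_3$ is large, \eqref{lowjet} holds outside $F_1$ by \eqref{basejet} and \eqref{packets}. For large $N$ we have $F_1\subset F$. At a point $x\in F_1$ condition on all coefficients except the $d+1$ that belong to the nearest point of the net. We see that $\mathbf ju(x)/W(x)$ has a density on $\R^{d+1}$ bounded by $N^C$. So $|\mathbf ju(x)|\le2\tau W(x)$ with probability at most $N^C\tau^{d+1}$.

The function $\mathbf ju/W$ is $N^C$-Lipschitz. A union bound over a net of $F_1$ with at most $N^C\tau^{-d}$ points therefore shows that $|\mathbf ju|\ge\tau W$ on all of $F_1$, except with probability $N^C\tau$. Taking for $\tau$ a large negative power of $N$ proves the claim. We fix such a function $u$.

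\emph{Step 3. Correction of the coefficients.} The error $f=\dv(a\nabla u)+\lambda bu$ has compact support in $U(t')$. The function $u_0$ contributes to it only on the supports of $a-1$ and $b-1$. There $\psi_l+t-\phi_*$ is bounded below by a positive constant for large $l$, so this contribution is exponentially small relative to $W$. Thus $|\partial^\alpha f|\le N^{C-P}W$ for $|\alpha|\le\nu+1$. Define
$$\omega=-\frac f{u^2+|\nabla u|^2},\qquad a'=a+\omega u,\qquad b'=b+\frac{\omega u-\dv(\omega\nabla u)}\lambda,$$
with $\omega=0$ outside $\mathbb B$. Then
$$\dv(a'\nabla u)+\lambda b'u=f+\omega(|\nabla u|^2+u^2)=0 .$$
By \eqref{upjet} and \eqref{lowjet}, the $C^\nu$ norms of $a'-a$ and $b'-b$ are at most $N^{C-P}$. We take $P>C$.

\emph{Step 4. Sign changes.} Let $B$ be a ball of generation $l$. Its radius $r=\varsigma^l$ satisfies $\lambda r^2\le1$. Suppose that $u$ does not change sign in $B$. Then the Harnack inequality and the interior gradient estimate give $|\mathbf ju(x)|\le N^C|u(x')|$ for all $x,x'\in\frac1{32}B$. By \eqref{upjet} and \eqref{lowjet}, the oscillation of $\log W$ on $\frac1{32}B$ is $O(\log N)$. But there $\log W=N(\psi_l+t)$, and by (c) the oscillation is at least $N\vartheta^{l+1}\ge\vartheta N^{1/4}$. This is a contradiction.

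\emph{Step 5. Simplicity.} Take a smooth $\chi\ge0$, $\chi\not\equiv0$, with compact support in $U(t')\cap\{u\ne0\}$. The function $u$ also solves \eqref{weighted} for the coefficients
$$a_s=a'+s\chi u^2,\qquad b_s=b'-s\,\frac{\dv(\chi u^2\nabla u)}{\lambda u}.$$
Integration by parts shows that the form $\int(a_s|\nabla v|^2-\lambda b_sv^2)$ equals $\mathfrak q_0(v)+s\,\mathfrak q_1(v)$, where $\mathfrak q_1(v)=\int\chi|u\nabla v-v\nabla u|^2$. Suppose that $\lambda$ is multiple for a sequence $s\downarrow0$. Choose $L^2$-normalized solutions $v_s$ orthogonal to $u$. A subsequence converges in $C^1$ to a solution $v\ne0$ of the problem with $s=0$, and $v\perp u$. Testing the equation for $v_s$ against $v$ gives $\mathfrak q_1(v_s,v)=0$. Hence $\mathfrak q_1(v)=0$, and $v$ is proportional to $u$ on an open set. By unique continuation it is proportional to $u$ everywhere, which is impossible. So $(a_s,b_s)$ with a small $s>0$ is the required pair.
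\end{proof}

\begin{proof}[Proof of the lower estimate in Theorem \ref{main}]
Start with the pair $(1,1)$. Apply Lemma \ref{step} repeatedly, with an increasing sequence of values of $t$, with $\nu=2,3,\dots$, and with increasing $l$. A simple eigenvalue and its normalized eigenfunction, in the uniform norm, depend continuously on the pair in $C^2$. So each pair that we produce has a $C^2$-neighborhood in which \eqref{weighted} has an eigenvalue in $[N^2,2N^2]$ whose eigenfunction changes sign in all balls of the corresponding generation. Choose the numbers $\delta$ so small that the pairs converge in $C^\infty$ to a pair $(a,b)$ lying in all these neighborhoods.

Given a large $n$, let $d$ be the even number in $\{n-2,n-1\}$. On $\mathbb M=S^d\times\mathbb T^{n-d}$ take the smooth metric
$$\frac ba\,g_{S^d}+b^2\Big(\frac ab\Big)^dd\theta_1^2+d\theta_2^2,$$
omitting the last term if $d=n-1$. Its volume density is $b$, and its Laplacian acts on functions on $S^d$ as $b^{-1}\dv(a\nabla\,\cdot\,)$. Thus for infinitely many $r=\varsigma^l$ there is an eigenfunction $\varphi_\lambda$ on $\mathbb M$, with $r^{-8\Gamma}\le\lambda\le8r^{-8\Gamma}$, which does not depend on the torus variables and has a zero in each ball of generation $l$.

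By (c), the harmonic function $\varphi_\lambda e^{\sqrt\lambda s}$ has at least $c\,r^{1/4-d}r^{-(n-d+1)}$ zeros in $\mathbb M\times[0,1]$ that are $r$-separated. We apply \eqref{nad} in dimension $n+1$ around each of them and obtain
$$H^{n-1}(\{\varphi_\lambda=0\})\ge c\,r^{-3/4}\ge c'\lambda^{3/(32\Gamma)},$$
with constants independent of $l$. Therefore $\alpha_n\ge3/(32\Gamma)$, and the bound on $\Gamma$ in Theorem \ref{wells} completes the proof.
\end{proof}

\section{Auxiliary lemmas}\label{aux}

\begin{proof}[Proof of Lemma \ref{limit}]
Choose a subsequence along which $N_k^{-1}\log\sup_B|u_k|$ has a limit in $[-\infty,0]$ for every open ball $B\Subset\Omega$ with rational center and radius. Let $\phi(x)$ be the infimum of these limits over the balls containing $x$. Then $\phi$ is upper semicontinuous. The second inequality in \eqref{hypo} is immediate, and the first follows from a finite covering of $F$.

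Suppose that $\phi-\psi$ has a local maximum, equal to $0$, at a point $x$ where $\psi$ is a strict barrier. Replace $\psi$ by its second order Taylor polynomial plus a small multiple of $|\cdot-x|^2$, so that the maximum becomes strict. The weight $\varphi=-\psi$ satisfies H\"ormander's condition at $x$:
$$\nabla\varphi\ne0,\qquad D^2\varphi(\nabla\varphi,\nabla\varphi)+D^2\varphi(\xi,\xi)>0\quad\text{if }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .$$
On a small ball $B$ centered at $x$ the condition holds with a uniform margin for all $g_k$ with large $k$. The Carleman estimate \cite[Chapter VIII]{Ho} then gives
$$\|e^{-N\psi}v\|_{L^2}\le C\|e^{-N\psi}\Delta_{g_k}v\|_{L^2}\qquad(v\in C_c^\infty(B),\ N\ge C).$$
Here $C$ depends only on the margin and on bounds for finitely many derivatives of the metric and the weight, so it is independent of $k$.

Take $v=\chi u_k$ and $N=N_k$, where $\chi$ is a cut-off equal to $1$ near $x$. By \eqref{hypo} and interior estimates, $|u_k|+|\nabla u_k|\le e^{N_k(\psi-c)}$ on the support of $\nabla\chi$, for some $c>0$ and large $k$. Hence $\|e^{-N_k\psi}\chi u_k\|_{L^2}\le Ce^{-cN_k}$. The local $L^2$--$L^\infty$ estimate on arbitrarily small balls around $x$ now gives $\phi(x)\le\psi(x)-c$, a contradiction.
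\end{proof}

The last lemma is the classical complex WKB construction, which goes back to \cite[Chapter VI]{Ho}; compare the packets in \cite{O3}.

\begin{lemma}\label{beam}
For every compact $\mathcal K\subset\mathcal A$ there is $c>0$ with the following property. Let $\mathcal P=h^2(\Delta+\mathbf v\cdot\nabla)+V$, where the real coefficients $\mathbf v,V$ belong to a bounded subset of $C^\infty$ near $0\in\R^d$ and $|V(0)|+|\nabla V(0)|\le c$. Let $(p,A)\in\mathcal K$, and let $K$ be a positive integer. For small $h$ there are real smooth functions $v_0,\dots,v_d$, supported in $|y|<h^{1/3}$, such that for $|\alpha|\le K$
$$h^{1+|\alpha|}|\partial^\alpha v_\mu|+h^{-K}|\partial^\alpha\mathcal Pv_\mu|\le\exp\frac{p\cdot y+\frac12A(y,y)}h,$$
and the matrix of their first jets at $0$ has an inverse of norm at most $h^{-2}$. The threshold for $h$ depends only on $K$, $\mathcal K$ and the bounds for the coefficients.
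\end{lemma}

\begin{proof}
Write $\mathcal D=\Delta+\mathbf v\cdot\nabla$. For complex functions $S$ and $w$,
$$e^{-S/h}\mathcal P(e^{S/h}w)=(\nabla S\cdot\nabla S+V)w+h(2\nabla S\cdot\nabla w+w\mathcal DS)+h^2\mathcal Dw .$$
If $c$ is small, there is $\xi\perp p$ with $|\xi|^2=|p|^2+V(0)$ for which
$$\tau=\frac{A(p,p)+A(\xi,\xi)+\frac12p\cdot\nabla V(0)}{|p|^2+|\xi|^2}$$
is bounded below by a positive constant. Put $\zeta=p+i\xi$ and $A_1=A-\tau I$. The linear conditions
$$A_2p=-A_1\xi,\qquad A_2\xi=A_1p+\tfrac12\nabla V(0)$$
have a bounded real symmetric solution $A_2$, since the choice of $\tau$ is exactly the compatibility condition $\xi\cdot A_2p=p\cdot A_2\xi$. Let $S$ begin with $\zeta\cdot y+\frac12(A_1+iA_2)(y,y)$. Then $\nabla S\cdot\nabla S+V=O(|y|^2)$.

The operator $\zeta\cdot\nabla$ maps the homogeneous polynomials of each degree onto those of the preceding degree. So the equation $\nabla S\cdot\nabla S+V=0$ can be solved in formal power series. The same is true for the transport equations
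$$2\nabla S\cdot\nabla w_j+w_j\mathcal DS=-\mathcal Dw_{j-1},\qquad w_{-1}=0,$$
for $w=\sum h^jw_j$, with $w_j(0)=0$ for $j\ge1$. For $v_0$ we prescribe $w_0(0)=1$. For $v_\mu$ with $\mu\ge1$ we prescribe $w_0(0)=0$ and $\nabla w_0(0)=e_\mu+i\beta$. The real vector $\beta$ is chosen so that $\zeta\cdot\nabla w_0(0)=0$, which is possible because $p$ and $\xi$ are independent. Each Taylor coefficient is bounded uniformly in the data.

Truncate all the series at a high finite order, and let $v_\mu=\chi(h^{-1/3}y)\operatorname{Re}(e^{S/h}w)$, where $\chi$ is a cut-off in the unit ball that equals $1$ near $0$. On the support,
$$\operatorname{Re}S\le p\cdot y+\tfrac12A(y,y)-\tfrac\tau4|y|^2 .$$
So the errors due to the cut-off are exponentially small in $h^{-1/3}$ relative to the weight. The errors due to the truncation are bounded by the weight times any prescribed power of $h$, if the order is high enough. Finally, $v_0(0)=1$ and $\nabla v_0(0)=O(1/h)$, while $v_\mu(0)=0$ and $\nabla v_\mu(0)=e_\mu+O(h)$ for $\mu\ge1$. This gives the bound for the inverse matrix.
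\end{proof}

\end{document}
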